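\documentclass[12pt]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conjecture}[thm]{Conjecture}
\newenvironment{claimproof}{\par\noindent\emph{Proof:} }{\hfill $\square_{Claim}$\bigskip}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\newcommand{\U}{\mathbb U}

\begin{document}

\title{Algebraic graphs of extremal girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\large\textbf{Abstract}\end{center}

Let $K$ be an algebraically closed field of any characteristic and let $k\geq2$. Let $\Gamma$ be a bipartite graph whose sides $V_1,V_2$ are irreducible varieties over $K$, and whose edges form an irreducible variety $E$ of larger dimension that dominates both. If $\Gamma$ has no cycle of length at most $2k$, then $\dim E\leq\frac{k+1}{2k}(\dim V_1+\dim V_2)$. We prove that equality is possible only for $k=2,3,5$, and that $\Gamma$ is then generically the incidence graph of the projective plane, the symplectic quadrangle or the split Cayley hexagon. For $k=4$ it is enough to forbid cycles of lengths $4$ and $8$.

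Hence no fixed system of polynomial equations that works for all large primes gives any other case of Erd\H os's girth conjecture.

\tableofcontents

\chapter{Introduction and general facts}\label{chIntro}

\section{Introduction}

Take the points and the lines of the projective plane over a field, and join each point to the lines through it. Since two lines meet only once, this bipartite graph has no cycle of length $4$. Over $\mathbb F_q$ it has about $q^2$ vertices on each side and about $q^3$ edges. Over an algebraically closed field each side has dimension $2$ and the set of edges has dimension $3$. In both senses it is as dense as a graph without $4$-cycles can be.

It is natural to look for similar graphs that avoid longer cycles. A graph with $M$ vertices and no cycle of length at most $2k$ has $O(M^{1+1/k})$ edges, and the following goes back to \cite{Erd}.

\begin{conjecture}\label{girth}(Erd\H os's Girth Conjecture)
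For each $k\geq2$ there is $c>0$ such that, for arbitrarily large $M$, some graph with $M$ vertices and no cycle of length at most $2k$ has at least $cM^{1+1/k}$ edges.
\end{conjecture}

The plane gives the case $k=2$. In \cite{Ben} Benson obtained $k=3$ and $k=5$ from the classical generalized quadrangles and hexagons. By the theorem of Feit and Higman \cite{FH}, finite generalized polygons give no other case. However, that theorem relies on exact counting, and it says nothing about graphs that only have the right order of magnitude. Much work has therefore gone into other graphs defined by polynomial equations, such as those of Lazebnik, Ustimenko and Woldar \cite{LUW}.

In \cite{SU} Shaska and Ustimenko studied the version of the problem in which cardinality is replaced by dimension. For an algebraic graph with sides $V_1,V_2$ and edge set $E$ (Definition \ref{defGraph}), the upper bound becomes
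\begin{equation}\label{bound}
\dim E\leq\Big(1+\frac1k\Big)\frac{\dim V_1+\dim V_2}{2}.
\end{equation}
The problem is to decide for which $k$ this bound is attained, and by which graphs. To our knowledge, no value of $k$ had been excluded.

The closest results concern much more rigid objects. In \cite{KT} Kramer and Tent proved that over an algebraically closed field of characteristic $0$ there are, up to duality, three algebraic generalized polygons. Their polygons are varieties whose geometric operations are morphisms. The same three geometries appear in the classification of complex projective manifolds of Picard number two with two smooth $\mathbb P^1$-fibrations \cite{Wat,OSWW}. For graphs that need not be polygons, Kronenthal and Lazebnik \cite{KL} proved uniqueness within certain explicit families of girth $8$. In the opposite direction, Tent \cite{Tent} built generalized $n$-gons of finite Morley rank for every $n\geq3$, so a good notion of dimension does not by itself restrict $k$.

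We solve the problem over algebraically closed fields of every characteristic.

First, we prove that equality in (\ref{bound}) forces $k\in\{2,3,5\}$, and that the graph is then generically isomorphic to one of the three classical examples. This is Theorem \ref{thmGirth}. No completeness, smoothness or symmetry is assumed, and neighborhoods of any positive dimension are allowed.

Second, for $k=4$ we prove that equality is impossible even when $6$-cycles are permitted. This is Theorem \ref{thmEight}. It concerns the problem of the densest graphs without $8$-cycles, since for finite graphs also forbidding $4$-cycles costs only a constant factor \cite{KO}.

It follows that, for $k\notin\{2,3,5\}$, a fixed system of polynomial equations that works for all large primes, or for all extensions of one finite field, misses Conjecture \ref{girth} by a power of $q$ (Corollary \ref{corFinite}). We also get a generic form of the theorem of Kramer and Tent for constructible polygons in all characteristics (Corollary \ref{corPolygon}). We do not decide Conjecture \ref{girth} for arbitrary finite graphs. In particular, we say nothing about constructions that work only for special primes, or whose degrees grow with $q$.

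The idea of controlling tangency by counting comes from Pinzon's work on Zilber's trichotomy in valued fields \cite[Section 2.4]{Pin}, which builds on \cite{KR} and \cite{HS}. There the slopes of plane curves are controlled by counting points of intersection, after a twist by a power of Frobenius when necessary. Relations among the slopes then produce the algebraic structure.

Our argument has a similar shape. Two vertices determine a curve in the product of their neighborhoods, and the girth limits the number of points of this curve on a horizontal or vertical line. This count forces the curve to be, up to Frobenius, the graph of a M\"obius transformation, and it tells us when the slope can vanish. The outcome is the identity in Proposition \ref{exchange}. Applying a valuation to it shows that $4\cos^2\frac{\pi}{k+1}$ is rational, and the same identity reconstructs the graph. The trichotomy itself is not used.

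Some other ideas are borrowed. Castle \cite{Cas} used a purity theorem to reduce to dimension one (see also \cite{CHY}), and we do likewise. For the classical graphs our identity is a form of the determinantal identity of Fomin and Zelevinsky \cite{FZ}. The rationality of a cosine is also what restricts $k$ in the earlier theorems of Feit--Higman type.

The document is organized as follows.

The rest of Chapter \ref{chIntro} fixes notation and lists the facts that we quote.

In Chapter \ref{chPrelim} we introduce generic polygons and prove the identity between their slopes.

In Chapter \ref{chGirth} we state and prove Theorem \ref{thmGirth}, and we apply it to generalized polygons.

In Chapter \ref{chEight} we prove Theorem \ref{thmEight} and pass to finite fields.

\section{Preliminaries on Model Theory}

We fix an algebraically closed field $K$. Let $p$ be its characteristic if this is positive, and let $p=1$ otherwise. We work in an algebraically closed field $\U$ of uncountable transcendence degree over $K$. The elements of $K$ are treated as constants, and sets of parameters are countable.

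We write $\dim(a/A)$ for the transcendence degree of $K(A,a)$ over $K(A)$. Genericity and independence refer to this dimension. Two tuples are \emph{conjugate over $A$} if an automorphism of $\U$ fixing $K(A)$ takes one to the other. The following can be found in Section 3.2 of \cite{Mar} and in \cite{Pil}.

\begin{fact}\label{acf}
\begin{enumerate}
\item $\acl(A)$ is the algebraic closure of $K(A)$, and $\dcl(A)$ is its perfect closure. They consist of the elements with finitely many conjugates over $A$ and with just one, respectively.
\item If a geometrically irreducible variety is defined over $\dcl(A)$, its generic points over $A$ are all conjugate over $A$.
\item Every extension of algebraically closed fields is elementary.
\end{enumerate}
\end{fact}

As $p$-th roots are unique, $z^a$ is well defined for $z\in\U$ and $0\leq a\in\mathbb Z[1/p]$.

\section{Valuations}

We need a classical theorem of Zariski and Abhyankar (see Proposition 3 of \cite{Abh}).

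\begin{fact}\label{ruled}
Let $R$ be a regular local ring of dimension $2$ with residue field $\kappa$. Let $w$ be a valuation of its fraction field that dominates $R$, and whose residue field is transcendental over $\kappa$. Then that residue field has the form $F(t)$, with $F$ finite over $\kappa$.
\end{fact}

\section{Algebraic Graphs}

\begin{defi}\label{defGraph}
An \emph{algebraic graph} is a triple $\Gamma=(V_1,V_2,E)$, where $V_1,V_2$ are irreducible varieties over $K$, and $E\subseteq V_1\times V_2$ is irreducible, locally closed and dominates both factors. We require the numbers
$$d_i:=\dim E-\dim V_i$$
to be positive. We regard $\Gamma$ as a bipartite graph on $V_1(K)\sqcup V_2(K)$.
\end{defi}

In this notation, (\ref{bound}) is equivalent to
\begin{equation}\label{bound2}
\dim E\geq\frac{k+1}{2}(d_1+d_2).
\end{equation}

\begin{defi}
Two algebraic graphs are \emph{generically isomorphic} if, possibly after exchanging the sides of one of them, their edge sets have generic points $(v_1,v_2)$ and $(v_1',v_2')$ with $\dcl(v_i)=\dcl(v_i')$ for $i=1,2$.
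\end{defi}

Equivalently, suitable dense open subsets of the two edge sets form subgraphs that are isomorphic by a constructible bijection. In characteristic $0$ this bijection is birational on each side. By Fact \ref{acf}(3), two graphs that are generically isomorphic over an algebraically closed extension of $K$ are so over $K$.

\begin{fact}\label{classical}(See \cite{VM})
Let $G$ be a simple algebraic group over $K$ of type $A_2$, $B_2$ or $G_2$, and let $k=2,3,5$ respectively. Let $P_1,P_2$ be the maximal parabolic subgroups containing a Borel subgroup $B$. Then $(G/P_1,G/P_2,G/B)$ is an algebraic graph of girth $2k+2$, with $\dim G/P_i=k$ and $\dim G/B=k+1$.
\end{fact}

These are the incidence graphs of the projective plane, the symplectic quadrangle and the split Cayley hexagon. We call them the \emph{classical graphs}.

\chapter{Preliminaries}\label{chPrelim}

This chapter contains the results that Chapters \ref{chGirth} and \ref{chEight} have in common. We fix an integer $k\geq2$ and an algebraic graph $\Gamma=(V_1,V_2,E)$.

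\section{Walks}

\begin{quote}
\textbf{Except in Corollaries \ref{corPolygon} and \ref{corFinite}, a \emph{vertex of type $i$} is a generic point of $V_i$ in $\U$, and an \emph{edge} is a generic point of $E$.}
\end{quote}

By Fact \ref{acf}(3), if $\Gamma$ has no cycle of some length, then these vertices and edges form no such cycle either. For a vertex $v$ of type $i$ we put $d(v)=d_i$. We let $N(v)$ be the set of vertices joined to $v$ by an edge.

\begin{defi}
$\Gamma$ is \emph{split} if the generic fibers of both projections $E\to V_i$ are geometrically irreducible.
\end{defi}

In a split graph, $N(v)$ is the set of generic points over $v$ of an irreducible variety of dimension $d(v)$.

\begin{lemma}\label{split}
There is a split algebraic graph $\Gamma'$ with the same three dimensions as $\Gamma$, and a map from its vertices onto those of $\Gamma$ that induces a bijection on edges.
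\end{lemma}

\begin{proof}
Let $V_i'$ be a variety whose function field is the algebraic closure of $K(V_i)$ in $K(E)$. Let $E'$ be the closure of the image of the rational map $E\dashrightarrow V_1'\times V_2'$. Then $K(E')=K(E)$, and $K(V_i')$ is algebraically closed in this field.
\end{proof}

\begin{defi}
A \emph{walk of length $m$} is a sequence of vertices $(v_0,\ldots,v_m)$ with $v_{j+1}\in N(v_j)$. Its \emph{ends} are $v_0$ and $v_m$. It \emph{backtracks at $j$} if $v_{j-1}=v_{j+1}$, and it is \emph{reduced} if it never backtracks. Its \emph{defect} is
$$d(v_0)+\cdots+d(v_{m-1})-\dim(v_1,\ldots,v_m/v_0).$$
It is \emph{free over $A$} if $\dim(v_{j+1}/A,v_0,\ldots,v_j)=d(v_j)$ for all $j<m$. It is \emph{free} if it is free over $\emptyset$, that is, if its defect is $0$.
\end{defi}

The defect equals $m\dim E-\sum_{0<j<m}\dim(v_j)-\dim(v_0,\ldots,v_m)$ for $m\geq1$, so it does not change when the walk is reversed. It does not increase on passing to a subwalk. Free walks are reduced, and the map of Lemma \ref{split} takes reduced walks to reduced walks. Two different reduced walks with the same ends, of lengths $l$ and $m$, give a cycle of length at most $l+m$.

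\begin{lemma}\label{walkVariety}
Assume that $\Gamma$ is split. The walks with a given length and initial type lie on an irreducible variety $P$ whose generic points are the free ones. The defect of a walk is the codimension of its locus in $P$.
\end{lemma}

\begin{proof}
Shrink $E$ so that both projections are flat and their nonempty fibers are geometrically irreducible. Let $P$ be the iterated fiber product of copies of $E$, with its reduced structure. It is built from $E$ by a sequence of open maps whose nonempty fibers are irreducible of dimension $d_1$ or $d_2$. So it is irreducible, and it has the dimension of a free walk.
\end{proof}

\begin{lemma}\label{moore}
Assume that $\Gamma$ is split and that every free walk of length $k$ is definable over its ends. Then (\ref{bound}) holds. It is an equality if and only if the ends of every such walk are independent.
\end{lemma}

\begin{proof}
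For a free walk $(v_0,\ldots,v_k)$ we have
$$d(v_0)+\cdots+d(v_{k-1})=\dim(v_k/v_0)\leq\dim(v_k)=\dim E-d(v_k).$$
Adding the inequalities for the two initial types gives (\ref{bound2}).
\end{proof}

\section{Generic Polygons}

\begin{defi}
A split algebraic graph is a \emph{generic $(k+1)$-gon} if:
\begin{itemize}
\item[(P1)] every free walk of length $k$ has independent ends and is definable over them;
\item[(P2)] every reduced walk of length $k$ and defect $1$ is algebraic over its ends.
\end{itemize}
\end{defi}

This notion is invariant under generic isomorphism.

\begin{quote}
\textbf{For the rest of Chapter \ref{chPrelim} we assume that $\Gamma$ is a generic $(k+1)$-gon.}
\end{quote}

\begin{lemma}\label{basic}
\begin{enumerate}
\item Two independent vertices of the appropriate types are joined by exactly one free walk of length $k$.
\item A free walk of length at most $k$ is definable over its ends.
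\item If $(v_0,\ldots,v_m)$ is free over $A$ and $m\geq k$, then $v_m$ is generic over $A,v_0,\ldots,v_{m-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independent pairs of given types are conjugate, and so are free walks of a given length and initial type. Thus (1) follows from (P1).

For (2), take two free walks of the same length with the same ends. Extend both to length $k$ by one continuation that is free over the two of them, and apply (1).

In (3), the last $k$ vertices have dimension $\dim(v_m)$ over the given parameters, by (P1). They are definable over $v_{m-k},v_m$, so $v_m$ alone has this dimension.
\end{proof}

\begin{prop}\label{curves}
\begin{enumerate}
\item $d_1=d_2=1$ and $\dim V_1=\dim V_2=k$.
\item For every vertex $v$, the Zariski closure of $N(v)$ is a rational curve.
\item Every vertex is interdefinable with a generic point of $\mathbb A^k$.
\end{enumerate}
\end{prop}

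\begin{proof}
Fix an initial type. Let $P$ be the variety of walks of length $k$, and let $\pi:P\to V\times V'$ send a walk to its ends. By (P1), $\pi$ is dominant and $K(P)$ is purely inseparable over $K(V\times V')$.

Take a free walk $(v_2,\ldots,v_k)$, a vertex $v_1\in N(v_2)$ generic over it, and $v_0=v_2$. The walk $b=(v_0,\ldots,v_k)$ backtracks at $1$ and nowhere else. Let $R$ be the local ring of $V\times V'$ at the locus of $\pi(b)$. It is regular, because $v_0$ and $v_k$ are smooth points.

(1) We adapt the usual proof of van der Waerden's purity theorem. Let $h$ be an affine coordinate of the second vertex of a walk such that $h(b)\notin\acl(v_0,v_k)$. For some power $q$ of $p$ we can write $h^q=\alpha/\beta$ with $\alpha,\beta\in R$ coprime. By the choice of $h$, $\beta$ is not a unit. So the zero set of $\beta\circ\pi$ has a component $Z$ of codimension $1$ through $b$. The function $\alpha\circ\pi=h^q\cdot(\beta\circ\pi)$ also vanishes on $Z$. Hence $\pi(Z)$ has codimension at least $2$.

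A generic point $z$ of $Z$ specializes to $b$, so its consecutive pairs are edges. Thus $z$ is a walk of defect $1$ that is not algebraic over its ends. By (P2) it backtracks. It can do so only at $1$, since it specializes to $b$. Its defect is then at least $d(v_1)$, so $d(v_1)=1$. The initial type was arbitrary, and (P1) now gives $\dim V_i=k$.

(2) By (1) and Lemma \ref{basic}(2), $b$ has defect $1$ and $\dim\pi(b)=2k-2$. So $R$ has dimension $2$. Choose a discrete valuation of $K(P)$ dominating the local ring at $b$. Its residue field contains $K(b)$, and it is purely inseparable over the residue field of the restriction to $K(V\times V')$. Let $F=\acl(v_0,v_k)$. By Fact \ref{ruled}, $v_1$ lies in the perfect closure of a field $F(t)$. As $v_1$ is generic in $N(v_0)$ over $F$, L\"uroth's theorem shows that this curve is rational.

(3) Let $(u_0,\ldots,u_k)$ be free, and put $F_j=\dcl(\acl(u_0),u_1,\ldots,u_j)$. The curve $N(u_j)$ has genus $0$ and has a smooth point over the perfect field $F_j$. Indeed, $F_0$ is algebraically closed, and for $j\geq1$ we can use $u_{j-1}$. So $u_{j+1}$ is interdefinable over $F_j$ with one element of $\U$. By (P1), $u_k$ is generic over $\acl(u_0)$ and is interdefinable over it with $k$ independent elements. Fact \ref{acf}(3) removes the parameters.
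\end{proof}

\begin{quote}
\textbf{Replacing $\Gamma$ by a generically isomorphic graph, we assume $V_1=V_2=\mathbb A^k$.}
\end{quote}

\section{Intersections and Slopes}

Let $(x,x')$ be the ends of a free walk of length $k-1$, with $x$ of type $i$. By Lemma \ref{basic}(2), $\dim(x,x')=2k-1$. So $(x,x')$ is a generic zero of an irreducible polynomial $\Delta_i$ over $K$, which involves both groups of variables. Conversely, every generic zero of $\Delta_i$ is the pair of ends of such a walk.

We say that two vertices \emph{match} if they have the types of such a pair. We write $\Delta$ for $\Delta_i$, since the first argument determines $i$. If $y$ and $y'$ match, so do their neighbors. Write
$$\Delta(x,x')=\lambda(x)\cdot\mu(x'),$$
where each of $\lambda$ and $\mu$ is a vector of linearly independent polynomials.

The first step is to count the intersection points of a neighborhood with a hypersurface $\Delta(-,x')=0$.

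\begin{lemma}\label{oneZero}
Let $y$ and $x'$ be independent vertices such that the elements of $N(y)$ match $x'$. There is exactly one $x\in N(y)$ with $\Delta(x,x')=0$.
\end{lemma}

\begin{proof}
The second vertex of the free walk of length $k$ from $y$ to $x'$ is a solution. For any solution $x$ we have
$$2k\leq\dim(y,x,x')=\dim(x,x')+\dim(y/x,x')\leq(2k-1)+1.$$
So $(x,x')$ is a generic zero of $\Delta$, and $y$ is generic in $N(x)$ over it. Then $y$, followed by the free walk of length $k-1$ from $x$ to $x'$, is a free walk. Now apply Lemma \ref{basic}(1).
\end{proof}

\begin{lemma}\label{lines}
For every vertex $y$, the vectors $\lambda(x)$ with $x\in N(y)$ span a space $L_y$ of dimension $2$ over $\U$, and no two of them are proportional. The same holds for the span $L'_{y'}$ of the vectors $\mu(x')$ with $x'\in N(y')$.
\end{lemma}

\begin{proof}
Let $A=\acl(y)$, and let $t\mapsto x(t)$ be a birational parametrization of the curve $N(y)$ over $A$. It maps $\U\setminus A$ bijectively onto $N(y)$. Take $x'$ generic over $A$. The rational function $t\mapsto\Delta(x(t),x')$ has no pole in $\U\setminus A$. By Lemma \ref{oneZero} it has a single zero $\tau$ there. Write the multiplicity of $\tau$ as $mq$, where $q$ is a power of $p$ and $m$ is invertible in $K$. Then
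$$\Delta(x(t),x')=g(t)\,c(x')\,\big(t^q-\theta(x')\big)^m,$$
where $g\in A(t)$ and $c\in A(x')$. Comparing coefficients shows that $\theta=\tau^q$ lies in $A(x')$, and it is not constant.

We show that $m=1$. Write $\theta=\alpha/\beta$ with $\alpha,\beta\in A[x']$ coprime, and take $t\in\U\setminus A$. No irreducible factor of the nonconstant polynomial $t^q\beta-\alpha$ is defined over $A$, since it would divide $\alpha$ and $\beta$. So such a factor occurs in $\Delta(x(t),-)$ with a positive multiplicity divisible by $m$. But $\Delta(x(t),-)$ is irreducible over $K(x(t))$ by Gauss's lemma. Hence the multiplicities of its factors over $\U$ are powers of $p$, and $m=1$.

The polynomials $\Delta(x(t),-)=g(t)(t^qc-c\theta)$ therefore span the plane generated by $c$ and $c\theta$, and no two are proportional. This is the statement for $\lambda$. Reversing the walks gives the statement for $\mu$.
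\end{proof}

The proof also shows that a quotient of two independent linear forms on $L_y$, evaluated at $\lambda(x(t))$, is a M\"obius function of $t^q$. So it identifies the generic points of $N(y)$ with the generic elements of $\U$, over any parameters that define $y$ and the two forms. The same holds for $L'_{y'}$.

Give $L_y$ and $L'_{y'}$ their reduced echelon bases, which are definable over $y$ and over $y'$ respectively. For $x_1,x_2\in N(y)$, let $[x_1,x_2]_y$ be the determinant of $\lambda(x_1),\lambda(x_2)$ in this basis. It vanishes only when $x_1=x_2$. Define $[x_1',x_2']'_{y'}$ in the same way from $\mu$.

\begin{defi}
If $y$ and $y'$ match, their \emph{slope} $\delta(y,y')$ is the determinant of the dot product $L_y\times L'_{y'}\to\U$ in the chosen bases.
\end{defi}

When $\delta(y,y')\neq0$, the curve $\Delta=0$ in $\mathbb P(L_y)\times\mathbb P(L'_{y'})$ is the graph of a M\"obius transformation. Its derivative is $\pm\delta(y,y')$ divided by the square of a linear form, which explains the name. We now use (P2) to locate the zeros of the slope.

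\begin{lemma}\label{slope}
Let $y,y'$ be matching vertices with $\dim(y,y')\geq2k-1$. If $\delta(y,y')=0$, then $\Delta(y,y')=0$.
\end{lemma}

\begin{proof}
Choose $x\in N(y)$ generic over $y,y'$.

\begin{claim}
The vertices $x$ and $y'$ are independent.
\end{claim}

\begin{claimproof}
This is clear if $y$ and $y'$ are independent. So assume $\dim(y/y')=k-1$, which gives $\dim(x,y/y')=k$. Suppose that $\dim(x/y')<k$. Then $y$ is generic in $N(x)$ over $x,y'$.

Let $(u_0,u_1,\ldots)$ be free over $y'$, with $u_0=y$ and $u_1=x$. Both $u_0$ and $u_2$ are generic in $N(u_1)$ over $u_1,y'$, so $(u_2,u_1)$ is conjugate to $(y,x)$ over $y'$. In the same way so is $(u_2,u_3)$, and so on. Thus $\dim(u_{2j}/y')=k-1$ for all $j$, against Lemma \ref{basic}(3).
\end{claimproof}

Let $(v_1,\ldots,v_{k+1})$ be the free walk from $v_1=x$ to $v_{k+1}=y'$. If $y=v_2$, then $\Delta(y,y')=0$ and we are done. Assume that $y\neq v_2$. Then $(y,v_1,\ldots,v_k)$ is a reduced walk of length $k$. Since $y'\in N(v_k)$, its dimension is at least $\dim(y,x,y')-1\geq2k-1$. So its defect is at most $1$, and (P1) and (P2) give
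$$x\in\acl(y,v_k).$$

By the claim, $\lambda(x)$ defines a nonzero linear form on $L'_{y'}$. Its kernel is spanned by $\mu(v_k)$, because $\Delta(x,v_k)=0$. Since $\delta(y,y')=0$, this line is the right kernel of the pairing $L_y\times L'_{y'}\to\U$. By Lemma \ref{lines} the line determines $v_k$, so $v_k\in\dcl(y,y')$. Hence $x\in\acl(y,y')$, contrary to the choice of $x$.
\end{proof}

\begin{prop}\label{exchange}
After multiplying the brackets by nonzero definable functions of their subscripts, there are non-negative $a_1,a_2\in\mathbb Z[1/p]$ with the following property. If $y$ has type $i$ and matches $y'$, then
\begin{equation}\label{identity}
\Delta(x_1,x_1')\Delta(x_2,x_2')-\Delta(x_1,x_2')\Delta(x_2,x_1')=[x_1,x_2]_y\,[x_1',x_2']'_{y'}\,\Delta(y,y')^{a_i}
\end{equation}
for all $x_1,x_2\in N(y)$ and $x_1',x_2'\in N(y')$.
\end{prop}

\begin{proof}
The left side equals $[x_1,x_2]_y[x_1',x_2']'_{y'}\,\delta(y,y')$. The slope is a polynomial in the coordinates of the two bases. So there are a power $q$ of $p$ and polynomials $Q,g,g'$ over $K$ such that
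$$\delta(y,y')^q=\frac{Q(y,y')}{g(y)g'(y')}$$
for all vertices of these types, whether independent or not.

Lemma \ref{slope}, applied to an independent pair, gives $Q\neq0$. Consider an irreducible factor of $Q$ that involves both groups of variables. Its generic zero is a pair of vertices of dimension $2k-1$. By the same lemma, this factor is $\Delta_i$ up to a constant. Therefore $\delta(y,y')=\gamma(y)\gamma'(y')\Delta(y,y')^{a_i}$ for some nonzero definable functions $\gamma,\gamma'$, which we absorb into the brackets.
\end{proof}

We call $a_1,a_2$ the \emph{exponents} of $\Gamma$, and we read their indices modulo $2$.

\chapter{The Case of Large Girth}\label{chGirth}

The goal of this chapter is the following classification.

\begin{thm}\label{thmGirth}
Let $k\geq2$, and let $\Gamma=(V_1,V_2,E)$ be an algebraic graph over an algebraically closed field of any characteristic. If $\Gamma$ has no cycle of length at most $2k$, then
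$$\dim E\leq\Big(1+\frac1k\Big)\frac{\dim V_1+\dim V_2}{2}.$$
Equality holds if and only if $k\in\{2,3,5\}$ and $\Gamma$ is generically isomorphic to the classical graph of girth $2k+2$.
\end{thm}

We restrict $k$ in Section \ref{secExponents} and prove uniqueness in Section \ref{secUnique}. The notation is that of Chapter \ref{chPrelim}.

\section{Finding the exponents}\label{secExponents}

\begin{prop}\label{cosine}
If $\Gamma$ is a generic $(k+1)$-gon, then $k$ is $2$, $3$ or $5$, and $a_1a_2$ is $1$, $2$ or $3$ respectively.
\end{prop}

\begin{proof}
Put $n=k+1$. Let $(v_0,\ldots,v_{2n})$ be a free walk with $v_1$ of type $1$. It is a generic point of the variety $P$ of such walks. For $0\leq j\leq n$ put
$$M_j=\Delta(v_j,v_{j+n}),$$
which is nonzero by Lemma \ref{basic}(3). For $0<j<n$, apply (\ref{identity}) to $y=v_j$ and $y'=v_{j+n}$, with their neighbors along the walk. As $\Delta(v_{j+1},v_{j+n-1})=0$, we get
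\begin{equation}\label{recurrence}
M_{j-1}M_{j+1}=[v_{j-1},v_{j+1}]_{v_j}\,[v_{j+n-1},v_{j+n+1}]'_{v_{j+n}}\,M_j^{a_j}.
\end{equation}

Now we let the walk backtrack in the middle. Take a free walk $(b_0,\ldots,b_{n-1},b_{n+2},\ldots,b_{2n})$ with the same initial type. Choose $b_n\in N(b_{n-1})$ generic over it, and put $b_{n+1}=b_{n-1}$. Then $b=(b_0,\ldots,b_{2n})$ has defect $1$. Let $w$ be a discrete valuation of $K(P)$ dominating the local ring at $b$, extended to the perfect closure. Put $e_j=w(M_j)$.

The two halves $(b_0,\ldots,b_n)$ and $(b_n,\ldots,b_{2n})$ are free. So $w$ is trivial on $\dcl(v_0,\ldots,v_n)$ and on $\dcl(v_n,\ldots,v_{2n})$. Hence $e_0=e_n=0$, and both brackets in (\ref{recurrence}) have value $0$. For $0<j<n$, the vertices $b_j$ and $b_{j+n}$ are the ends of a free walk of length $n-2=k-1$. So $M_j$ vanishes at $b$. We have shown that
$$e_0=e_n=0,\qquad e_j>0\ \text{ and }\ e_{j-1}+e_{j+1}=a_je_j\quad(0<j<n).$$

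As $n\geq3$, it follows that $a_1,a_2>0$. The real numbers $u_j=\sqrt{a_j}\,e_j$ satisfy $u_{j-1}+u_{j+1}=\sqrt{a_1a_2}\,u_j$. Multiplying by $\sin(j\pi/n)$ and summing over $0<j<n$ gives
$$2\cos\frac\pi n\ \sum_j u_j\sin\frac{j\pi}{n}=\sqrt{a_1a_2}\ \sum_j u_j\sin\frac{j\pi}{n}.$$
The sum is positive, so $a_1a_2=4\cos^2(\pi/n)=2+2\cos(2\pi/n)$. This number is rational, is an algebraic integer, and lies in $[1,4)$. Hence it is $1$, $2$ or $3$, and $n$ is $3$, $4$ or $6$.
\end{proof}

\section{Finding an isomorphism}\label{secUnique}

\begin{lemma}\label{faithful}
Let $\Gamma$ be a generic $(k+1)$-gon whose edges form no cycle of length at most $2k$. If $v,u$ are vertices of the same type and $\Delta(v,-)$, $\Delta(u,-)$ are proportional, then $v=u$.
\end{lemma}

\begin{proof}
Let $(v_0,\ldots,v_{k-1})$ be free over $u$, with $v_0=v$. Its last vertex has dimension $k-1$ over $u,v$ and is a zero of $\Delta(u,-)$. So there is a free walk $(u_0,\ldots,u_{k-1})$ with $u_0=u$ and $u_{k-1}=v_{k-1}$.

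Suppose that $u\neq v$, and let $j\leq k-2$ be the largest index with $u_j\neq v_j$. Extend $(v_0,\ldots,v_j)$ by vertices $z_{j+1},\ldots,z_{k-1}$, freely over everything chosen so far. As before, a free walk of length $k-1$ joins $u$ to $z_{k-1}$. But
$$(u_0,\ldots,u_j,v_{j+1},v_j,z_{j+1},\ldots,z_{k-1})$$
is a reduced walk of length $k+1$ with the same ends. This gives a cycle of length at most $2k$.
\end{proof}

\begin{prop}\label{unique}
Let $\Gamma$ and $\Gamma^*$ be generic $(k+1)$-gons whose edges form no cycle of length at most $2k$. Then they are generically isomorphic.
\end{prop}

\begin{proof}
We first make the exponents agree. For $s\in\mathbb Z$, we may raise $\Delta_2$ and the two brackets built from it to the power $p^s$. This preserves (\ref{identity}) and replaces $(a_1,a_2)$ by $(p^sa_1,p^{-s}a_2)$. Since Frobenius is an automorphism of $\U$, it does not affect the uses of Lemmas \ref{lines} and \ref{faithful} below.

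By Proposition \ref{cosine}, $m=a_1a_2\in\{1,2,3\}$ depends only on $k$. The positive divisors of $m$ in $\mathbb Z[1/p]$ are the numbers $p^s$ and $mp^s$. So, after exchanging sides if necessary, both graphs have exponents $(1,m)$.

Next we put coordinates on $\Gamma$. Take an infinite free walk $f=(f_0,f_1,\ldots)$ in which $f_1$ matches the vertices of type $1$. Define $c_r\in\dcl(f_0,\ldots,f_r)$ by $c_0=c_1=1$ and
$$c_{r-1}c_{r+1}[f_{r-1},f_{r+1}]'_{f_r}=c_r^{a_r}\qquad(r\geq1).$$
Let $v$ be a vertex independent from $f$, and let $\epsilon\in\{0,1\}$ be congruent to its type modulo $2$. For $r\equiv\epsilon\pmod 2$ put
$$\varphi_r(v)=c_r\,\frac{\Delta(v,f_r)}{\Delta(v,f_\epsilon)}.$$
An edge $e$ independent from $f$ thus has a sequence of nonzero coordinates $\Phi(e)=(\varphi_r)_{r\geq0}$, with $\varphi_0=\varphi_1=1$. The odd terms come from one of its vertices and the even terms from the other.

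\begin{claim}\label{claimIndependent}
The elements $\varphi_2,\varphi_3,\ldots$ are algebraically independent over $K$.
\end{claim}

\begin{claimproof}
Let $r\geq1$, and let $v$ be the vertex of $e$ that matches $f_{r+1}$. Up to a nonzero factor in $\dcl(e,f_0,\ldots,f_r)$, the element $\varphi_{r+1}$ equals
$$\Delta(v,f_{r+1})\big/[f_{r-1},f_{r+1}]'_{f_r}.$$
This comes from a quotient of two linear forms on $L'_{f_r}$. They are independent, because only the second one vanishes at $f_{r-1}$. So $\varphi_{r+1}$ is transcendental over $e,f_0,\ldots,f_r$.
\end{claimproof}

\begin{claim}\label{claimDetermines}
Each vertex $v$ independent from $f$ is definable over $f$ and its coordinates $\varphi_r(v)$.
\end{claim}

\begin{claimproof}
Let $u$ be a conjugate of $v$ over these parameters. The functions $\Delta(v,-)/\Delta(v,f_\epsilon)$ and $\Delta(u,-)/\Delta(u,f_\epsilon)$ agree at $f_r$ for every $r\equiv\epsilon$. By Lemma \ref{basic}(3), the vertices $f_{\epsilon+2kj}$, $j\geq0$, are independent. So one of them is generic over $u,v,f_\epsilon$, and the two functions are equal. Lemma \ref{faithful} gives $u=v$.
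\end{claimproof}

Now keep one vertex $y$ of $e$, of parity $\epsilon$, and replace the other vertex $x$ by a generic $z\in N(y)$. Put
$$T=\frac{[x,z]_y\,\Delta(y,f_\epsilon)^{a_\epsilon}}{\Delta(x,f_{1-\epsilon})\,\Delta(z,f_{1-\epsilon})}.$$
As a function of $z$, this again comes from a quotient of two independent linear forms. So every $T$ that is generic over the data chosen so far comes from a vertex $z\in N(y)$ that is generic over those data. We call this replacement the \emph{move with parameter $T$}.

For $r\geq1$ with $r\equiv\epsilon$, the identity (\ref{identity}) with $y'=f_r$ reads
\begin{equation}\label{move}
\varphi_{r-1}(x)\varphi_{r+1}(z)-\varphi_{r+1}(x)\varphi_{r-1}(z)=T\varphi_r(y)^{a_r}.
\end{equation}
Starting from $\varphi_{1-\epsilon}(z)=1$, these equations determine all the coordinates of the new edge from $\Phi(e)$ and $T$. They depend on $\Gamma$ only through its exponents.

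Make the same construction for $\Gamma^*$, with a walk $f^*$ and an edge $e^*$. By Claim \ref{claimIndependent}, after applying an automorphism of $\U$ over $K$ to $(f^*,e^*)$, we may assume that $\Phi(e)=\Phi^*(e^*)$. Let $A=\{e,f,e^*,f^*\}$, and choose $T_1,\ldots,T_{k+1}$ independent and generic over $A$. In both graphs perform the moves with these parameters, replacing the vertices of types $1$ and $2$ alternately.

Let $(v_1,v_2)$ and $(v_1^*,v_2^*)$ be the final edges. By Lemma \ref{basic}(3), they are generic over $A$. By (\ref{move}), they have the same coordinates. So Claim \ref{claimDetermines} shows that $v_i$ and $v_i^*$ are interdefinable over $A$, for $i=1,2$. The graphs are therefore generically isomorphic over $\acl(A)$, and hence over $K$.
\end{proof}

\section{Proof of Theorem \ref{thmGirth}}

\begin{proof}
Let $\Gamma'$ be the split graph given by Lemma \ref{split}. Its edges form no cycle of length at most $2k$, since such a cycle would map to a closed reduced walk in $\Gamma$. Thus every reduced walk of length $k$ in $\Gamma'$ is definable over its ends, and Lemma \ref{moore} gives the inequality. The classical graphs attain equality by Fact \ref{classical}.

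Assume that equality holds. By Lemma \ref{moore}, $\Gamma'$ is a generic $(k+1)$-gon. Proposition \ref{cosine} gives $k\in\{2,3,5\}$.

Suppose that two different vertices $v,u$ of $\Gamma'$ have the same image in $\Gamma$. Take a vertex $z$ of the appropriate type that is generic over both, and join it to $v$ and to $u$ by free walks of length $k$. Their last edges differ. So their images are different reduced walks of length $k$ with the same ends, which is impossible. Hence the map of Lemma \ref{split} is bijective on vertices, and $\Gamma$ is generically isomorphic to $\Gamma'$.

The same argument applies to the classical graph of girth $2k+2$. Proposition \ref{unique} finishes the proof.
\end{proof}

A \emph{generalized $n$-gon} is a bipartite graph of diameter $n$ and girth $2n$.

\begin{corollary}\label{corPolygon}
Let $n\geq3$, and consider a generalized $n$-gon whose two sides and set of edges are constructible over $K$. Assume that every vertex has infinitely many neighbors. Then $n\in\{3,4,6\}$ and all neighborhoods have dimension $1$. Moreover, each irreducible component of maximal dimension of the set of edges is generically isomorphic to a classical graph.
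\end{corollary}

\begin{proof}
Shortest paths give a definable bijection between the neighborhoods of any two vertices at distance $n$. Any two vertices of the same type are linked by a chain of such pairs \cite[Section 1.5]{VM}. So the dimension $d_i>0$ of a neighborhood depends only on the type $i$, and $d_1=d_2$ if $n$ is odd.

Every edge is reached from a fixed one by at most $n$ steps, which replace the two vertices alternately. Hence the set $E$ of edges has $\dim E\leq\frac n2(d_1+d_2)$. Let $E_0\subseteq E$ be irreducible and locally closed of maximal dimension. Its projections have dimensions $\dim E-d_i$, so it is an algebraic graph with the same $d_1,d_2$. For $k=n-1$, the inequality (\ref{bound2}) must then be an equality, and Theorem \ref{thmGirth} applies.
\end{proof}

The word ``generically'' cannot be removed. The slanted symplectic quadrangles of \cite{GJS} are constructible and are not classical.

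\chapter{The Case of Eight-Cycles}\label{chEight}

In this chapter we treat $k=4$ while allowing cycles of length $6$.

\begin{thm}\label{thmEight}
Let $\Gamma=(V_1,V_2,E)$ be an algebraic graph over an algebraically closed field of any characteristic. If $\Gamma$ has no cycle of length $4$ or $8$, then
$$\dim E<\frac54\cdot\frac{\dim V_1+\dim V_2}{2}.$$
\end{thm}

By an \emph{octagon} we mean a closed walk of length $8$ that does not backtrack anywhere, even at its base point. The graph $\Gamma$ has no octagon. Indeed, an octagon with a repeated vertex breaks into two closed reduced walks, and each would have length at least $6$.

The absence of octagons and of $4$-cycles passes to the graph of Lemma \ref{split}. So we may assume that $\Gamma$ is split.

\section{Walks of length three}

\begin{defi}
A \emph{twin} of a walk is a different walk that is conjugate to it over its ends.
\end{defi}

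As there are no $4$-cycles, two different reduced walks of length $3$ with the same ends differ at both interior vertices.

\begin{lemma}\label{three}
A free walk of length $3$ has no twin. A reduced walk of length $3$ and defect $1$ has finitely many twins.
\end{lemma}

\begin{proof}
We start with a forbidden configuration.

\begin{claim}\label{claimOverlap}
Let $(u_0,\ldots,u_4)$ be a reduced walk. There cannot be both a twin $(u_0,v_1,v_2,u_3)$ of $(u_0,\ldots,u_3)$ with $v_2\neq u_4$, and a twin $(u_1,w_2,w_3,u_4)$ of $(u_1,\ldots,u_4)$ with $w_2\neq u_0$.
\end{claim}

\begin{claimproof}
We would have $v_1\neq u_1$ and $w_3\neq u_3$. So $(u_0,v_1,v_2,u_3,u_4,w_3,w_2,u_1,u_0)$ would be an octagon.
\end{claimproof}

Suppose that a free walk of length $3$ has a twin. Then all of them do, as they are conjugate up to reversal. Let $(u_0,\ldots,u_4)$ be free. Choose a twin of $(u_0,\ldots,u_3)$ that is independent from $u_4$ over that subwalk. Then $v_2\neq u_4$, in the notation of Claim \ref{claimOverlap}. In the same way, choose a twin of $(u_1,\ldots,u_4)$ with $w_2\neq u_0$. This contradicts the claim.

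Now suppose that $(u_0,\ldots,u_3)$ is reduced, has defect $1$ and has infinitely many twins. We can then find twins whose interior vertices avoid any given finite set.

Assume first that $u_3\notin\acl(u_0,u_1,u_2)$, and let $z\neq u_3$ be a conjugate of $u_3$ over $u_0,u_1,u_2$. Choose a twin $(u_0,v_1,v_2,u_3)$ of our walk, and a twin $(u_0,w_1,w_2,z)$ of $(u_0,u_1,u_2,z)$ with $w_1\neq v_1$. Then
$$(u_0,v_1,v_2,u_3,u_2,z,w_2,w_1,u_0)$$
is an octagon. The case $u_0\notin\acl(u_1,u_2,u_3)$ is symmetric.

In the remaining case, both subwalks of length $2$ have the same dimension as the whole walk. Since the defect is $1$, they are free. So $(u_3,u_2,u_1)$ is conjugate to $(u_1,u_2,u_3)$, and there is $u_4$ such that $(u_4,u_3,u_2,u_1)$ is conjugate to $(u_0,u_1,u_2,u_3)$. Both of these walks have infinitely many twins, which contradicts Claim \ref{claimOverlap}.
\end{proof}

\section{Proof of Theorem \ref{thmEight}}

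\begin{proof}
Let $(v_0,\ldots,v_4)$ be a reduced walk of defect at most $1$. As there are no octagons, each twin agrees with it at $v_1$ or at $v_3$. So each twin comes from a twin of $(v_1,\ldots,v_4)$ or of $(v_0,\ldots,v_3)$. By Lemma \ref{three}, the walk has finitely many twins, and it has none if it is free.

Thus (P2) holds for $k=4$, and free walks of length $4$ are definable over their ends. Lemma \ref{moore} gives the weak inequality. It also shows that, in case of equality, $\Gamma$ would be a generic $5$-gon. By Proposition \ref{cosine} there is no such graph.
\end{proof}

Finally we return to Conjecture \ref{girth}. It is enough to consider bipartite graphs, since passing to the bipartite double cover does not decrease the girth.

\begin{corollary}\label{corFinite}
Let $V_1$, $V_2$ and $E\subseteq V_1\times V_2$ be given by fixed Boolean combinations of polynomial equations. Assume one of the following:
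\begin{itemize}
\item the coefficients are integers, and $q$ ranges over all sufficiently large primes;
\item the coefficients lie in a finite field, and $\mathbb F_q$ ranges over all its finite extensions.
\end{itemize}
Let $k=4$ or $k\geq6$, and let $N\geq1$ be an integer. Suppose that the graphs of $\mathbb F_q$-points have $O(q^N)$ vertices and no cycle of length at most $2k$. For $k=4$, cycles of length $6$ may be allowed. Then the number of edges is
$$O\big(q^{N(1+1/k)-1/k}\big).$$
\end{corollary}

\begin{proof}
Let $K$ be the algebraic closure of the prime field of the coefficients. A forbidden cycle over $K$ lies in a finite field or in a number field. In the second case it reduces to a forbidden cycle modulo every large prime that splits completely. So there is no forbidden cycle over $K$. Applying the Lang--Weil estimates \cite{LW} over fields $\mathbb F_q$ chosen in the same way, we get $\dim V_i\leq N$.

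Write $E$ as a finite union of irreducible locally closed sets $E_0$. If $\dim E_0>N$, then $E_0$ and the closures of its projections form an algebraic graph. Theorems \ref{thmGirth} and \ref{thmEight} give $k\dim E_0<(k+1)N$, and this inequality is obvious if $\dim E_0\leq N$. Hence $k\dim E\leq(k+1)N-1$. As $|E(\mathbb F_q)|=O(q^{\dim E})$, the bound follows.
\end{proof}

\end{document}
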